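\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cyc}{\sum_{\mathrm{cyc}}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large Symplectic or Contact Lie Groups of Large Dimension}

\bigskip\bigskip

\noindent{\LARGE Introduction}

\medskip

Let $G$ be a connected Lie group with Lie algebra $\g$. A left invariant symplectic form on $G$ amounts to a nondegenerate scalar $2$-cocycle $\omega$ on $\g$. If $\dim\g=2m+1$, a left invariant contact form amounts to a linear form $\alpha$ on $\g$ with $\alpha\wedge(d\alpha)^m\neq0$.

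Khakimdjanov, Goze and Medina \cite{KGM} decided which filiform Lie algebras carry a contact form, and listed the nilpotent symplectic Lie algebras of dimension $\le6$. The families of their list have at most two parameters. In arbitrary dimension one has inductive constructions (\cite{MR}, \cite{Di}, \cite{BC}, \cite{ABD}) and results on special classes (\cite{Mi}). These leave two basic questions open. How many parameters does the classification need? What does a general symplectic or contact Lie algebra look like?

For Lie algebras without further structure, such questions go back to the study of the variety of laws by Vergne \cite{Ve} and by Kirillov and Neretin \cite{KN}; see also \cite{GK}. Neretin \cite{Ne} proved that the variety of $n$-dimensional laws has dimension $\frac2{27}n^3+O(n^{8/3})$. To our knowledge its exact dimension was not known for large $n$, and in the symplectic and contact cases not even the leading term was known.

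This paper answers these questions in every sufficiently large dimension. Put
\[
\sigma_m=\frac{m(m+1)(2m+1)}6,\qquad e_n=\Big\lfloor\frac{2n+1}3\Big\rfloor .
\]
The table gives the exact dimension of four varieties of laws, and describes the general point of their components of that dimension. In the first two lines the form $\omega$, or the pair $(\alpha,d\alpha)$, is fixed.

\begin{center}
\begin{tabular}{lll}
Lie algebras & dimension of the variety & general point\\ \hline
symplectic, $\dim 2m$ & $\sigma_m+m-2$ & $2$-step nilpotent\\
contact, $\dim 2m+1$ & $\sigma_m+2m-1$ & solvable, without center\\
nilpotent, $\dim n$ & $\frac12(n-e_n)e_n(e_n+1)$ & $2$-step nilpotent\\
all, $\dim n$ & $\frac12(n-e_n)e_n(e_n+1)+e_n$ & solvable, without center
\end{tabular}
\end{center}

\noindent The largest component is unique, except that there are two in the third line when $n\equiv1\pmod3$. We prove more: outside some explicit families the dimension drops by a quadratic amount. We deduce that the classification of the symplectic Lie algebras of dimension $2m$ up to symplecto-isomorphism needs exactly
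\[
\tfrac13\,(m^3-3m^2-m)
\]
parameters.

Section 1 contains the tools. Its main point is that every Lie algebra of dimension $n$ is a sum $H\oplus U$ with $[U,U]\subset H$, where $H$ is a subalgebra with $O(\sqrt n)$ generators. Section 2 treats the variety of all laws (Theorem \ref{lie}). Section 3 treats the contact and symplectic laws (Theorems \ref{contact} and \ref{symp}). Section 4 gives the numbers of parameters (Theorem \ref{par}) and lists the general algebras.

Some ideas are borrowed. Lower bounds from $2$-step nilpotent objects go back to Higman \cite{Hi}. The use of a subobject with few generators to control the commutators is due to Sims \cite{Si}. It underlies \cite{Ne} and \cite{Po}, and for $p$-groups it was refined by Newman and Seeley to an error term $O(n^{5/2})$ (see \cite{BNV}). Differentiating at a point of maximal rank is classical for spaces of matrices; compare \cite{Fl}.

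We use the following conventions. The ground field is $\C$ until the last remark, which covers real Lie groups. A \emph{law} is an alternating bracket satisfying the Jacobi identity, and ``$2$-step nilpotent'' includes abelian. A set \emph{depends on at most $N$ parameters} if it lies in a constructible set of dimension $\le N$. The symbol $\cyc$ denotes the sum over the cyclic permutations of $x,y,z$. The estimates $O(\cdot)$ and $o(\cdot)$ are uniform: they depend only on $n$ or $m$. We do not compute the dimension from which the theorems hold.

\section{Linear algebra of Lie algebra laws}

In this section $E$ is a vector space of dimension $n$ and $t=\lceil\sqrt n\,\rceil$.

\subsection{A subalgebra with few generators}

\begin{proposition}\label{frame}
Let a law on $E$ and a vector $x_0\in E$ be given. There is a decomposition of vector spaces $E=H\oplus U$ such that $[U,U]\subset H$, where $H$ is a subalgebra which contains $x_0$ and is generated by at most $5t$ elements.
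\end{proposition}

\pf We use twice the following standard fact. If $T(s)$ is a holomorphic curve of linear maps whose rank never exceeds that of $T(0)$, then $T'(0)$ maps the kernel of $T(0)$ into its image.

Let $r_p$ be the largest possible dimension of the span of the brackets $[y_i,z_j]$, $1\le i\le p$, $1\le j\le t$. As $r_0=0$ and $r_{t+1}\le n\le t^2$, there is $p\le t$ with $r_{p+1}-r_p<t$. Fix general vectors $y_1,\dots,y_p,z_1,\dots,z_t$. Let $Y$ be the span of the $y_i$ and $B$ the span of the $[y_i,z_j]$. Let $\Sigma$ be the closed set of those $y$ for which $\ad y:E\to E/B$ has rank $<t$.

For general $y_{p+1}$, the span $B'$ of $B$ and the $[y_{p+1},z_j]$ has dimension $r_{p+1}$. So $\dim B'/B<t$, and there is a relation
\[
\sum_{i\le p+1}\ \sum_{j\le t}a_{ij}[y_i,z_j]=0
\]
with $a_{p+1,j_0}=1$ for some $j_0$. Move $z_{j_0}$ in an arbitrary direction $v$, and apply the fact to the map $\C^{p+1}\otimes\C^t\to E$ given by the brackets. We find that $y=\sum_ia_{ij_0}y_i$ satisfies $[y,v]\in B'$ for every $v$. Thus $\Sigma$ meets $y_{p+1}+Y$. It follows that $\Sigma+Y$ is dense, so $\Sigma$ has a component $\Sigma_0$ of codimension $\le p$.

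Take a smooth point $y$ of $\Sigma_0$ at which the rank of $\ad y:E\to E/B$ is maximal on $\Sigma_0$. Let $N$ be the kernel of this map and $\Theta$ the tangent space of $\Sigma_0$ at $y$. The fact gives $[\Theta,N]\subset B+[y,E]$. So $U_0=\Theta\cap N$ has codimension $<2t$ and satisfies $[U_0,U_0]\subset B+[y,E]$.

Let $H$ be generated by $x_0$, by $y_1,\dots,y_p,z_1,\dots,z_t$, by a basis of $B+[y,E]$ modulo $B$, and by a basis of a complement of $U_0$. These are at most $5t$ elements. Take for $U$ a complement of $H$ contained in $U_0$. \eop

A \emph{frame} of a law consists of $H$ and $U$ as in Proposition \ref{frame}, of generators $x_1,\dots,x_{5t}$ of $H$, and of the endomorphisms $\ad x_i$. The frames of all the laws on $E$ depend on $O(n^{5/2})$ parameters.

\begin{lemma}\label{diff}
If the laws $[\ ,\ ]$ and $[\ ,\ ]+\varphi$ have a common frame, then $\varphi\in\Hom(\Lambda^2(E/H),H)$ and
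\begin{align}
&\cyc[x,\varphi(y,z)]=0 &&(x,y,z\in U),\label{a}\\
&[h,\varphi(y,z)]=\varphi([h,y],z)+\varphi(y,[h,z]) &&(h\in H,\ y,z\in E).\label{b}
\end{align}
\end{lemma}

\pf The vectors having the same adjoint map for both laws form a subalgebra, so $\varphi(H,E)=0$. Also $\varphi(U,U)\subset H$. Hence $\varphi(x,\varphi(y,z))=0$, and the Jacobi identity of the second law reads
\[
\cyc\big([x,\varphi(y,z)]+\varphi(x,[y,z])\big)=0 .
\]
Both equations are special cases of this one. \eop

\subsection{Two lemmas}

\begin{lemma}\label{wedge}
Let $\beta:W\to E^*\otimes F$ be an injective linear map, and let $E'\subset E^*$ be a subspace of dimension $d\ge3$. The map
\[
\Lambda^2E'\otimes W\to\Lambda^3E^*\otimes F,\qquad \eta\otimes w\mapsto\eta\wedge\beta(w),
\]
has rank at least $\frac13\binom{d-1}2\dim W$.
\end{lemma}

\pf Take a basis $(\xi_i)$ of $E^*$ which begins with a basis of $E'$, and a basis $(f_j)$ of $F$. Order the monomials $\xi_I\otimes f_j$ first by $j$ and then by $\sum_{i\in I}2^i$. Choose a basis of $W$ whose images have distinct leading monomials. Suppose that $\xi_i\otimes f_j$ leads $\beta(w)$, and that $a<b\le d$ are different from $i$. Then $\xi_{\{a,b,i\}}\otimes f_j$ leads $\xi_a\wedge\xi_b\wedge\beta(w)$. Each monomial is obtained in this way at most three times. \eop

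Let $Q$ be a vector space. Consider a collection of pairs $(a,b)$ of linear maps with values in $Q$, where $a$ and $b$ have the same source and $a$ is surjective. A \emph{couple} is an element $(a(\gamma),b(\gamma))$ of $Q\times Q$, for one of these pairs and some $\gamma$.

\begin{lemma}\label{greedy}
Let $(q_1,r_1),\dots,(q_l,r_l)$ be a maximal sequence of couples whose $2l$ vectors are linearly independent, and let $S$ be their span. If $\dim Q/S\ge2$, then for each pair $(a,b)$ there is a scalar $\lambda$ with $b\equiv\lambda a$ modulo $S$.
\end{lemma}

\pf Work modulo $S$. By maximality, $b(\gamma)=\lambda(\gamma)a(\gamma)$ whenever $a(\gamma)\ne0$. If $a(\gamma)$ and $a(\gamma')$ are independent, considering $\gamma+\gamma'$ shows that $\lambda(\gamma)=\lambda(\gamma')$. As $a$ has rank $\ge2$, the function $\lambda$ is constant outside $\Ker a$. By linearity $b=\lambda a$ everywhere. \eop

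\subsection{The twisted bracket}

Given an alternating bracket on $E$ and $\chi\in E^*$, put
\[
\nu_\chi(x,y)=[x,y]-\chi(x)y+\chi(y)x,\qquad \beta_\chi(v)(x)=[x,v]-2\chi(x)v .
\]
Let $\Delta_\chi$ be the span of the values of $\nu_\chi$, and let $Z_\chi=\Ker\beta_\chi$. For $\chi=0$ these are the derived algebra and the center. Since $[v,v]=0$, the form $\chi$ vanishes on $Z_\chi$. We have
\[
\cyc[x,\chi(y)z-\chi(z)y]=-2\cyc\chi(x)[y,z]=-2\cyc\chi(x)\nu_\chi(y,z).
\]
So, whatever $\chi$ is, the Jacobi identity is equivalent to
\begin{equation}\label{J}
\cyc\beta_\chi(\nu_\chi(y,z))(x)=0 .
\end{equation}

\begin{proposition}\label{second}
Fix $\chi$ and subspaces $Z\subset C\subset E$, and put $\rho=\dim C/Z$. Consider the laws such that $\Delta_\chi+Z=C$ and $Z_\chi\cap C=Z$. Their maps $\beta=\beta_\chi|_C$ depend on at most $6\rho^2n$ parameters. The difference $\varphi$ of two such laws with the same $\beta$ lies in $\Hom(\Lambda^2(E/C),C)$ and satisfies
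\begin{equation}\label{lin}
\cyc\beta(\varphi(y,z))(x)=0 .
\end{equation}
\end{proposition}

\pf Choose $a_i,b_i\in E$, $1\le i\le\rho$, such that the $\nu_\chi(a_i,b_i)$ form a basis of $C/Z$. This takes $2\rho n$ parameters. For each of these $2\rho$ vectors $a$, record the two linear maps
\[
\nu_\chi(a,\cdot):E\to C/Z,\qquad \beta(\cdot)(a):C/Z\to E .
\]
This takes $4\rho^2n$ parameters. By (\ref{J}),
\[
\beta(\nu_\chi(a_i,b_i))(x)=-\beta(\nu_\chi(b_i,x))(a_i)-\beta(\nu_\chi(x,a_i))(b_i),
\]
so $\beta$ is a rational function of the recorded data. Two laws with the same $\beta$ agree on $E\times C$, and they agree modulo $C$. Subtracting their identities (\ref{J}) gives (\ref{lin}). \eop

\section{The variety of Lie algebra laws}

Let $\mathcal L_n$ be the variety of laws on $E$, where $n\ge2$, and let $\mathcal N_n$ be the subvariety of nilpotent laws.

\subsection{Standard laws}

Choose a subspace $C$ of codimension $e$, a form $\chi$ vanishing on $C$, and an alternating bracket with $\Delta_\chi\subset C\subset Z_\chi$. By (\ref{J}) this bracket is a law. We call it \emph{standard}. Let $\mathcal M_e$ be the set of these laws, and $\mathcal M_e^0$ the subset where $\chi=0$.

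The sets $\mathcal M^0_e$ make up the $2$-step nilpotent laws. If $\chi\ne0$, take $x$ with $\chi(x)=1$. Then $\ad x$ acts as $2$, $1$, $0$ on $C$, $\Ker\chi/C$, $E/\Ker\chi$. So the algebra is a graded $2$-step nilpotent algebra extended by its degree derivation. It is solvable and has no center.

For given $C$ and $\chi$, the brackets with $C$ are prescribed, and $\nu_\chi$ is an arbitrary $C$-valued form on a complement of $C$. Put
\[
F(e)=(n-e)e+(n-e)\binom e2=\tfrac12(n-e)e(e+1).
\]
Then $\mathcal M_e^0$ and $\mathcal M_e$ are irreducible, of dimension at most $F(e)$ and $F(e)+e$. Equality holds when $n-e\le\binom e2$. Indeed $\chi$ is a fixed multiple of $x\mapsto\operatorname{tr}\ad x$, and $C=\Delta_\chi$ for a general member.

\subsection{The largest components}

\begin{proposition}\label{firstlie}
Let $n$ be large. Outside a set of dimension at most $\frac2{27}n^3-\frac12n^{11/4}$, every law admits a form $\chi$ such that
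\[
\dim\Delta_\chi\le\tfrac n3+o(n),\qquad \dim\Delta_\chi/(\Delta_\chi\cap Z_\chi)=o(n).
\]
\end{proposition}

\pf For a law with a frame, put $Q=E/H$. Let $\Phi$ be the space of solutions of (\ref{a}) and (\ref{b}) in $\Hom(\Lambda^2Q,H)$. By Lemma \ref{diff}, the laws having a frame with $\dim\Phi<\frac2{27}n^3-n^{11/4}$ depend on at most $\frac2{27}n^3-n^{11/4}+O(n^{5/2})$ parameters. We discard them.

Take any other law and a frame of it, and put $d=\dim Q$. The function $\frac12(n-d)d^2$ has its maximum $\frac2{27}n^3$ at $d=\frac23n$. Hence $d=\frac23n+o(n)$, and $\Phi$ has codimension $o(n^3)$ in $\Hom(\Lambda^2Q,H)$. We draw four consequences.

(i) Let $H_1$ be the centralizer of $U$ in $H$. Apply Lemma \ref{wedge} to the injection $H/H_1\to U^*\otimes E$ given by the bracket. It shows that (\ref{a}) imposes at least $\frac13\binom{d-1}2\dim H/H_1$ conditions. So $\dim H/H_1=o(n)$.

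(ii) Apply Lemma \ref{greedy} to $H^*$ and the pairs $(\mathrm{id},{}^t(\ad h|_H))$, $h\in H$. By (\ref{b}), if $\varphi\in\Phi$ and $q_i\circ\varphi=0$, then $r_i\circ\varphi=0$. So $\Phi$ has codimension at least $l\binom d2$, and $l=o(n)$. The annihilator of the $q_i$ and $r_i$ is a subspace $H_2\subset H$ of codimension $o(n)$, on which each $h\in H$ acts by a scalar $\psi(h)$.

(iii) Apply Lemma \ref{greedy} to $Q$ and the pairs $(\mathrm{id},\ad h)$, $h\in H$. By (\ref{b}), if $\varphi\in\Phi$ and $\varphi(q_i,\cdot)=0$, then $\varphi(r_i,\cdot)=0$. Using the first $l'=\min(l,\lfloor d/4\rfloor)$ couples, we see that $\Phi$ has codimension at least $l'(d-2l')(n-d)$. So $l=o(n)$. We obtain a subspace $S\subset Q$ of dimension $o(n)$ such that each $h\in H$ acts on $Q/S$ by a scalar $\chi(h)$.

(iv) The space $\Hom(\Lambda^2(Q/S),H_2)$ has dimension $(\frac2{27}-o(1))n^3$, so it contains a nonzero element of $\Phi$. Equation (\ref{b}) for this element gives $\psi=2\chi$.

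Extend $\chi$ by zero on $U$. Then $H_1\cap H_2\subset Z_\chi$. Since $[U,U]\subset H$, (iii) shows that $\Delta_\chi$ lies in the preimage of $S$ in $E$. This preimage has dimension $\frac n3+o(n)$ and contains $H_1\cap H_2$ with codimension $o(n)$. \eop

\begin{theorem}\label{lie}
Let $n$ be sufficiently large.

$(a)$ The laws which are not standard depend on at most $F(e_n)-n^2/15$ parameters.

$(b)$ $\dim\mathcal L_n=F(e_n)+e_n$. The closure of $\mathcal M_{e_n}$ is the only component of this dimension.

$(c)$ $\dim\mathcal N_n=F(e_n)$. The components of this dimension are the closure of $\mathcal M^0_{e_n}$ and, if $n\equiv1\pmod3$, the closure of $\mathcal M^0_{e_n-1}$.
\end{theorem}

\pf We have $F(e+1)-F(e)=\frac12(e+1)(2n-2-3e)$. So $F(e)+e$ is maximal only at $e_n$. The function $F$ is maximal only at $e_n$ and, if $n\equiv1\pmod3$, at $e_n-1$. Hence $(b)$ and $(c)$ follow from $(a)$.

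For $(a)$ it suffices to consider the laws which satisfy the conclusion of Proposition \ref{firstlie}. Put $C=\Delta_\chi$, $Z=C\cap Z_\chi$, $\rho=\dim C/Z$ and $e=\dim E/C$. Then $\rho=o(n)$ and $e\ge\frac23n-o(n)$. If $\rho=0$ the law is standard.

Fix $e$ and $\rho\ge1$. The triple $(\chi,C,Z)$ depends on $(n-e)e+O(\rho n)$ parameters. By Proposition \ref{second}, $\beta$ depends on $O(\rho^2n)$ more. As $\beta$ is injective on $C/Z$, Lemma \ref{wedge} shows that the solutions of (\ref{lin}) form a space of dimension at most $(n-e)\binom e2-\frac\rho3\binom{e-1}2$. The total is at most
\[
F(e)+O(\rho^2n)-\frac\rho3\binom{e-1}2\le F(e_n)-\rho\Big(\frac2{27}-o(1)\Big)n^2 .
\]
Since $\frac2{27}>\frac1{15}$, this proves $(a)$. \eop

\section{Contact or symplectic laws}

Let $(V,\omega)$ be a symplectic vector space of dimension $2m$, with $m\ge3$. Let $\mathcal S_m$ be the variety of laws on $V$ such that
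\begin{equation}\label{closed}
\cyc\omega([x,y],z)=0 .
\end{equation}
Put $E=V\oplus\C R$. Extend $\omega$ by $\omega(R,\cdot)=0$, and define $\alpha$ by $\alpha(V)=0$ and $\alpha(R)=1$. Let $\mathcal C_m$ be the variety of laws on $E$ with $d\alpha=\omega$, that is, $\alpha([x,y])=-\omega(x,y)$. These laws also satisfy (\ref{closed}).

The orbits of $Sp(V)$ in $\mathcal S_m$ and in $\mathcal C_m$ are the classes of symplectic and of contact Lie algebras of dimension $2m$ and $2m+1$. Contactization, that is, central extension by $-\omega$, identifies $\mathcal S_m$ with the set of laws of $\mathcal C_m$ for which $R$ is central (see \cite{KGM}).

\subsection{The linear spaces of brackets}

For a subspace $P\subset V$ put
\[
\Psi(P)=\Big\{\varphi\in\Hom(\Lambda^2(V/P),P):\ \cyc\omega(\varphi(x,y),z)=0\Big\}.
\]
Let $I=P\cap P^\perp$, $u=\dim I$, $s=\dim P/I$ and $w=\dim P^\perp/I=2m-2u-s$. Taking $z\in P$ shows that the elements of $\Psi(P)$ have values in $I$. The form $\omega$ embeds $I$ in $(V/P)^*$, which has dimension $u+w$. Then $\Psi(P)$ is the kernel of the exterior product
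\begin{equation}\label{prod}
\Lambda^2(V/P)^*\otimes I\to\Lambda^3(V/P)^*,
\end{equation}
whose cokernel has dimension $\binom w3$. Therefore
\begin{equation}\label{dimpsi}
\dim\Psi(P)=g(u)-\tfrac12su(u+1),\quad\text{where } g(u)=\tfrac13u(u^2-1)+(m-u)u(u+1).
\end{equation}
Note that
\begin{equation}\label{g}
g(u)=\tfrac13m^3-\tfrac13(m-u)^2(m+2u)+O(m^2).
\end{equation}
The isotropic subspaces of dimension $u$ form an irreducible variety of dimension $\gamma(u)=2mu-\frac12u(3u-1)$. Put $f(k)=g(m-k)+\gamma(m-k)$. Expanding,
\[
f(k)=\sigma_m+mk(2-k)+\tfrac16k(4k^2-15k-1).
\]
For $2\le k\le m$ we have $mk(2-k)\le k^2(2-k)$, whence $f(k)\le\sigma_m-\sigma_k$. So
\begin{equation}\label{f}
f(0)=\sigma_m,\qquad f(1)=\sigma_m+m-2,\qquad f(k)\le\sigma_m-5\quad(k\ge2).
\end{equation}

We shall need some particular elements of $\Psi(P)$. Identify $Q=V/I^\perp$ with $I^*$ by $z\mapsto\omega(\cdot,z)$. Let $T(Q)$ be the space of trilinear forms $c$ on $Q$ which are alternating in the first two variables and have cyclic sum zero. Its dimension is $\frac13u(u^2-1)$. The formula $c(x,y,z)=\omega(\varphi(x,y),z)$ identifies it with a subspace of $\Psi(P)$.

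Given a decomposition $Q=Q_1\oplus Q_2\oplus Q_3$ and $\tau\in\Lambda^2Q_3^*\otimes Q_2^*$, define
\begin{equation}\label{ctau}
c_\tau(x,y,z)=\tau(x,y,z)-\tfrac12\tau(y,z,x)-\tfrac12\tau(z,x,y).
\end{equation}
Then $c_\tau\in T(Q)$. It vanishes as soon as one argument is in $Q_1$, and $c_\tau(x,y,z)=\tau(x,y,z)$ for $z\in Q_2$.

\subsection{Standard contact laws}

Suppose that a law of $\mathcal C_m$ has an ideal $\C z_0$ with $\alpha(z_0)=-1$. Identify the quotient algebra with $V$, and denote its law by $[\ ,\ ]_V$. There is a character $\chi$ of this quotient such that
\begin{equation}\label{ext}
[x,y]=[x,y]_V+\omega(x,y)z_0,\qquad[x,z_0]=3\chi(x)z_0\qquad(x,y\in V).
\end{equation}
Applying $\alpha$ to the second relation gives $\omega(z_0,\cdot)=-3\chi$, so $\chi$ determines $z_0$. The component along $z_0$ of the Jacobi identity is
\begin{equation}\label{lcs}
\cyc\omega([x,y]_V,z)=3\cyc\chi(x)\omega(y,z).
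\end{equation}
In other words, the quotient is locally conformally symplectic. Conversely, a law on $V$ and a character $\chi$ satisfying (\ref{lcs}) define by (\ref{ext}) a point of $\mathcal C_m$. From now on $\nu_\chi$, $\Delta_\chi$ and $Z_\chi$ refer to $[\ ,\ ]_V$.

Choose an isotropic subspace $Z\subset V$ of dimension $m-k$, a form $\chi\in(V/Z)^*$, and an alternating bracket on $V$ which satisfies (\ref{lcs}) and $\Delta_\chi\subset Z\subset Z_\chi$. This bracket is a law by (\ref{J}), and $\chi$ is a character of it. We call the resulting contact law \emph{standard}. Let $\mathcal C_{m,k}$ be the set of these laws, and $\mathcal S_{m,k}$ the subset where $\chi=0$.

In a symplectic Lie algebra the center is orthogonal to the derived algebra. Hence the sets $\mathcal S_{m,k}$ make up the $2$-step nilpotent laws of $\mathcal S_m$. If $\chi\ne0$, take $x\in V$ with $\chi(x)=1$. Then $\ad x$ acts as $3,2,1,0$ on the successive quotients of the flag
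\[
0\subset\C z_0\subset Z+\C z_0\subset\Ker\chi+\C z_0\subset E .
\]
So it is diagonalizable and defines a grading $\C x\oplus\g_1\oplus\g_2\oplus\g_3$, with summands of dimensions $1$, $m+k-1$, $m-k$, $1$. This algebra is solvable and has no center. In particular $\mathcal C_{m,k}\cap\mathcal S_m=\mathcal S_{m,k}$.

\begin{lemma}\label{std}
We have $\dim\mathcal S_{m,k}\le f(k)$ and $\dim\mathcal C_{m,k}\le f(k)+m+k$. For $k=1$ both sets are irreducible and equality holds.
\end{lemma}

\pf For given $Z$ and $\chi$, the admissible brackets form an affine space under $\Psi(Z)$, or the empty set. This gives the inequalities.

Let $k=1$. We show that the set is never empty. We look for an alternating $Z$-valued map $\nu=\nu_\chi$ such that $\nu(x,v)=\chi(x)v$ for $v\in Z$, and such that the $3$-form
\[
\cyc\big(\omega(\nu(x,y),z)-\chi(x)\omega(y,z)\big)
\]
is zero. Take any $\nu$ satisfying the first condition. The $3$-form then vanishes when one argument is in $Z$, so it belongs to $\Lambda^3(V/Z)^*$. For $P=Z$ we have $w=2$, so (\ref{prod}) is surjective. We can therefore cancel the $3$-form by adding to $\nu$ an element of $\Hom(\Lambda^2(V/Z),Z)$.

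The triples $(Z,\chi,[\ ,\ ]_V)$ thus form an irreducible variety of dimension $f(1)+m+1$. Those with $\chi=0$ form one of dimension $f(1)$. A contact law arises from finitely many $\chi$, because $3\chi$ is a weight of its adjoint representation. Finally $Z=\Delta_\chi$ for a general triple of either variety. Indeed $\Psi(Z)$ contains surjective maps: let one vector of $Z^\perp/Z$ act by a nondegenerate symmetric map $V/Z^\perp\to Z$. \eop

\subsection{The structure of most contact laws}

\begin{proposition}\label{firstcontact}
Let $m$ be large. Outside a set of dimension at most $\frac13m^3-\frac12m^{11/4}$, every law of $\mathcal C_m$ admits an isotropic subspace $Z_0\subset V$ of dimension $m-o(m)$ and a vector $z_0$ with $\alpha(z_0)=-1$ having the following property. If $\chi=-\frac13\omega(z_0,\cdot)$, then for all $x,y\in E$ and $v\in Z_0$,
\begin{gather}
[x,v]=2\chi(x)v+\omega(x,v)z_0,\qquad[x,z_0]=3\chi(x)z_0,\label{s1}\\
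[x,y]\equiv\chi(x)y-\chi(y)x\pmod{Z_0^\perp}.\label{s2}
\end{gather}
\end{proposition}

\pf We use frames with $R\in H$, and put $P=H\cap V$. The difference of two laws of $\mathcal C_m$ with such a common frame lies in $\Psi(P)$. Let $\Phi$ be the space of solutions of (\ref{a}) and (\ref{b}) in $\Psi(P)$. As in Proposition \ref{firstlie}, we discard the laws having a frame with $\dim\Phi<\frac13m^3-m^{11/4}$.

Take any other law and a frame of it. Put $I=P\cap P^\perp$. In this proof orthogonals are taken in $E$, so $H\subset I^\perp$ and $U$ maps onto $Q=E/I^\perp=I^*$. By (\ref{dimpsi}) and (\ref{g}), we have $u=\dim I=m-o(m)$, and $\Phi$ has codimension $o(m^3)$ in $\Psi(P)$. So $\Phi_0=\Phi\cap T(Q)$ has codimension $o(m^3)$ in $T(Q)$.

Apply Lemma \ref{greedy} to $Q$ with two kinds of pairs.

(i) For each $\ell\in E^*$ the source is $U$. Here $a(x)$ is the class of $x$, and $b(x)$ is the form $v\mapsto\ell([x,v])$ on $I$.

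(ii) For each $h\in H$ the source is $E^*$. Here $a(\ell)=\ell|_I$, and $b(\ell)$ is the form $v\mapsto\ell([h,v])$ on $I$.

Let $(q,r)$ be a couple, and suppose that $c\in\Phi_0$ vanishes as soon as one argument is $q$. We claim that $c(\cdot,\cdot,r)=0$. Let $\varphi$ correspond to $c$. In case (i) we have $\varphi(x,\cdot)=0$, so (\ref{a}) gives $\ell([x,\varphi(y,z)])=0$ for $y,z\in U$. In case (ii) we have $\ell\circ\varphi=0$, so (\ref{b}) gives $\ell([h,\varphi(y,z)])=0$. This proves the claim.

Take the first $l'=\min(l,\lfloor u/4\rfloor)$ couples of a maximal sequence. Let $Q_1$ be the span of their $q_i$, let $Q_2$ be the span of their $r_i$, and let $Q_3$ be a complement. By the claim, no nonzero form (\ref{ctau}) belongs to $\Phi_0$. Hence $l'\binom{u-2l'}2=o(m^3)$, and $l=o(m)$.

Let $Z_0\subset I$ be the annihilator of the space $S$ of Lemma \ref{greedy}. It has dimension $m-o(m)$. The pairs (i) give $\ell([x,v])=\lambda(\ell)\omega(v,x)$ for $x\in U$ and $v\in Z_0$, with $\lambda$ linear in $\ell$. So $[x,v]=\omega(x,v)z_0$ for a fixed vector $z_0$. The pairs (ii) give $[h,v]=\psi(h)v$ for a linear form $\psi$ on $H$. Extend $\psi$ by zero on $U$. Since $\omega(H,Z_0)=0$, we obtain
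\begin{equation}\label{star}
[x,v]=\psi(x)v+\omega(x,v)z_0\qquad(x\in E,\ v\in Z_0).
\end{equation}
Applying $\alpha$ gives $\alpha(z_0)=-1$.

For the moment define $\chi=-\psi-\omega(z_0,\cdot)$. From (\ref{closed}) and (\ref{star}),
\begin{equation}\label{dual}
\omega([x,y],v)=\chi(x)\omega(y,v)-\chi(y)\omega(x,v),
\end{equation}
which is (\ref{s2}). Now $[U,U]\subset H\subset Z_0^\perp$, and $U$ maps onto $E/Z_0^\perp$. Hence $\chi$ vanishes on $U$. The subspace $T(Q/S)$ of $T(Q)$ has dimension $(\frac13-o(1))m^3$, so it contains a nonzero element of $\Phi_0$. This element has values in $Z_0$ and vanishes on $Z_0^\perp\times E$. For it, (\ref{b}) gives $\psi=2\chi$ on $H$. Therefore $\psi=2\chi$ on $E$, and $\omega(z_0,\cdot)=-3\chi$.

It remains to show that $\varepsilon(x)=[x,z_0]-3\chi(x)z_0$ is zero. By (\ref{star}) and (\ref{dual}), the Jacobi identity for $x,y,v$ reads
\[
\psi([x,y])\,v=\omega(y,v)\varepsilon(x)-\omega(x,v)\varepsilon(y).
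\]
As $\dim Z_0\ge3$, this forces $\psi([x,y])=0$. Given $x$, choose $v\ne0$ in $Z_0$ with $\omega(x,v)=0$, and then $y$ with $\omega(y,v)\ne0$. We get $\varepsilon(x)=0$. \eop

\subsection{The largest components}

\begin{theorem}\label{contact}
Let $m$ be sufficiently large.

$(a)$ The laws of $\mathcal C_m$ which are not standard depend on at most $\sigma_m-m^2/7$ parameters.

$(b)$ $\dim\mathcal C_m=\sigma_m+2m-1$. The closure of $\mathcal C_{m,1}$ is the only component of this dimension.
\end{theorem}

\pf Assertion $(b)$ follows from $(a)$, Lemma \ref{std} and (\ref{f}).

For $(a)$ it suffices to consider the laws which satisfy the conclusion of Proposition \ref{firstcontact}. Such a law has the form (\ref{ext}), with $Z_0\subset Z_\chi$. Putting $z=v\in Z_\chi$ in (\ref{lcs}) gives $\omega(\nu_\chi(x,y),v)=0$. So $\Delta_\chi\subset Z_\chi^\perp$, orthogonals being now taken in $V$.

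Let $Z$ be a maximal isotropic subspace of $Z_\chi$ containing $Z_0$, and put $C=\Delta_\chi+Z$. Then $C\subset Z^\perp$, so $\rho=\dim C/Z=o(m)$. The maximality of $Z$ gives $C\cap Z_\chi=Z$. If $\rho=0$ the law is standard.

Let $\rho\ge1$. Put $I=C\cap C^\perp$, which contains $Z$. Fix $\rho$, $u=\dim I$ and $j=\dim I/Z$. The subspace $Z$ depends on $\gamma(u-j)=\gamma(u)+O(\rho m)$ parameters. The form $\chi$ and the subspace $C$ depend on $O(\rho m)$ more. By Proposition \ref{second}, applied to $V$, the map $\beta$ depends on $O(\rho^2m)$ more.

When all these are fixed, the difference of two laws lies in $\Psi(C)$, by (\ref{lcs}), and satisfies (\ref{lin}). By (\ref{dimpsi}),
\[
\dim\Psi(C)=g(u)-\tfrac12(\rho-j)u(u+1).
\]
To count the conditions (\ref{lin}), write $Q=V/I^\perp$ as $Q_2\oplus Q_3$ with $Q_2=Z^\perp/I^\perp=(I/Z)^*$. For $\tau\in\Lambda^2Q_3^*\otimes I/Z$, the element $c_\tau$ of $\Psi(C)$ is equal to $\tau$ modulo $Z$. The map $\beta$ vanishes on $Z$ and is injective on $I/Z$. By Lemma \ref{wedge}, equation (\ref{lin}) imposes at least $\frac j3\binom{u-j-1}2$ conditions on $\Psi(C)$.

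As $u-j=\dim Z=m-o(m)$, the total number of parameters is at most
\[
\gamma(u)+g(u)+O(\rho^2m)-\frac{\rho-j}2u(u+1)-\frac j3\binom{u-j-1}2
\le f(1)-\rho\Big(\frac16-o(1)\Big)m^2 .
\]
This is less than $\sigma_m-m^2/7$ for large $m$. \eop

\begin{theorem}\label{symp}
Let $m$ be sufficiently large.

$(a)$ The laws of $\mathcal S_m$ which are not $2$-step nilpotent depend on at most $\sigma_m-m^2/7$ parameters.

$(b)$ $\dim\mathcal S_m=\sigma_m+m-2$. The closure of $\mathcal S_{m,1}$ is the only component of this dimension.
\end{theorem}

\pf Since $\mathcal C_{m,k}\cap\mathcal S_m=\mathcal S_{m,k}$, assertion $(a)$ follows from Theorem \ref{contact}. Lemma \ref{std} and (\ref{f}) then give $(b)$. \eop

\begin{remark}
$(a)$ The center of a contact Lie algebra lies in $\C R$, so the nilpotent laws of $\mathcal C_m$ belong to $\mathcal S_m$. They include $\mathcal S_{m,1}$. Hence Theorem \ref{symp}$(b)$ also describes the varieties of nilpotent symplectic laws and of nilpotent contact laws.

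$(b)$ The general contact Lie algebra is not obtained by contactization. The contactizations of the general symplectic Lie algebras lie in the largest component of $\mathcal C_m$, with codimension $m+1$.
\end{remark}

\section{The number of parameters and the general algebras}

Let an algebraic group $\Gamma$ act on a variety $X$ of laws, and let $X_j$ be the union of the orbits of dimension $j$. The \emph{number of parameters} of the classification, also called the modality, is $\max_j(\dim X_j-j)$. Let $\mathcal P$ be the variety of pairs $(\mu,\delta)$, where $\mu\in X$ and $\delta\in\operatorname{Lie}\Gamma$ is a derivation of $\mu$. Over $X_j$ its fibres have dimension $\dim\Gamma-j$. So the number of parameters is $\dim\mathcal P-\dim\Gamma$.

\begin{theorem}\label{par}
Let $m$ and $n$ be sufficiently large.

$(a)$ For the symplectic Lie algebras of dimension $2m$, up to symplecto-isomorphism, the number of parameters is $\frac13(m^3-3m^2-m)$.

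$(b)$ For the Lie algebras of dimension $n$, up to isomorphism, it is
\[
\max_{0\le d\le n}\tfrac12(n-d)d(d+3)-n^2+1 .
\]
\end{theorem}

\pf $(a)$ Since $\dim Sp(V)=m(2m+1)$, we must show that
\[
\dim\mathcal P=\sigma_m+\tfrac12m(m+1).
\]
For a subspace $Z\subset V$, we identify $S^2Z$ with the space of elements of $\mathfrak{sp}(V)$ whose image lies in $Z$. These are also the elements which vanish on $Z^\perp$.

Let $V^+$ be the orthogonal sum of $V$ and a symplectic plane with basis $w,w'$. Let $\delta,\delta'\in\mathfrak{sp}(V)$ be commuting derivations of $\mu\in\mathcal S_m$. Extend $\mu$ to $V^+$ by $[w,x]=\delta x$, $[w',x]=\delta'x$ and $[w,w']=0$. This gives a law $\mu(\delta,\delta')\in\mathcal S_{m+1}$.

Consider first the pairs for which $\mu(\delta,0)$ is $2$-step nilpotent. They are the pairs in $\Psi(Z)\times S^2Z$ for some isotropic $Z\subset V$. For $\dim Z=m-k$ they depend on at most $f(k)+\frac12(m-k)(m-k+1)$ parameters. By (\ref{f}) this is largest for $k=0$, where it equals $\sigma_m+\frac12m(m+1)$. That value is attained, because a general $\delta\in S^2Z$ determines $Z$.

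For the other pairs, apply Proposition \ref{firstcontact} to the contactization of $\mu(\delta,0)$. The exceptional pairs depend on fewer than $\frac13m^3$ parameters. For the remaining ones we read (\ref{s1}) and (\ref{s2}) in $V^+$, that is, modulo the central vector $R$. All brackets lie in $V$, so
\[
0=\omega([w,z_0],w)=-9\chi(w)^2 .
\]
Likewise $\chi(w')=0$. Hence $\delta$ vanishes on $Z_1=Z_0\cap V$, which has dimension $m-o(m)$. There are two cases.

If $\chi=0$, then $z_0=0$ in $V^+$ and $Z_1$ is central. Every $\delta'\in S^2Z_1$ is then a derivation of $\mu$ with $\delta\delta'=\delta'\delta=0$. None of the laws $\mu(\delta,\delta')$ is $2$-step nilpotent. By Theorem \ref{symp}$(a)$, the number of parameters of these pairs $(\mu,\delta)$ is at most
\[
\sigma_{m+1}-\tfrac17(m+1)^2-\big(\tfrac12-o(1)\big)m^2=\sigma_m+\big(\tfrac12-\tfrac17+o(1)\big)m^2 .
\]

If $\chi\ne0$, choose $x\in V$ with $\chi(x)=1$. Let $V_2\subset V$ be the eigenspace of $\ad x$ for the eigenvalue $2$. It contains $Z_2=Z_1\cap x^\perp$, so $\mu$ is not nilpotent. By (\ref{s2}),
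\[
V_2\subset(\ad x-1)V\subset Z_1^\perp+\C x,
\]
so $Z_2$ has codimension $o(m)$ in $V_2$. Now $\mu$ depends on at most $\sigma_m-m^2/7$ parameters, $x$ on $2m$, the subspace $Z_2\subset V_2$ on $o(m^2)$, and $\delta\in S^2(Z_2^\perp)$ on $(\frac12+o(1))m^2$. We get the same bound as in the first case. It is smaller than $\sigma_m+\frac12m(m+1)$.

$(b)$ Here $\mathcal P$ is the subvariety of $\mathcal L_{n+1}$ formed by the laws for which a fixed hyperplane $E$ is an ideal. Take a standard law, with $C=\Delta_\chi$. Its derived algebra is $C$ if $\chi=0$, and $\Ker\chi$ otherwise. So it lies in $\mathcal P$ exactly when $C\subset E$ and $\chi|_E=0$. For $\dim C=n-d$, these laws depend on at most
\[
(n-d)d+1+(n-d)\binom{d+1}2=\tfrac12(n-d)d(d+3)+1
\]
parameters. Equality holds when $n-d\le\binom{d+1}2$, in particular at the maximum over $d$. This maximum differs from $\dim\mathcal L_{n+1}$ by $O(n)$. By Theorem \ref{lie}$(a)$ it is therefore equal to $\dim\mathcal P$. \eop

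We end with the list of the general algebras. The brackets which are not written, and do not follow by antisymmetry, are zero. The constants are subject only to
\[
c_{ijl}=-c_{jil},\qquad c_{ijl}+c_{jli}+c_{lij}=0,\qquad q^a_{il}=q^a_{li}.
\]

\noindent\textbf{Symplectic, dimension $2m$}

\smallskip\noindent The basis is $X_i,Z_i$ $(1\le i\le m-k)$ and $Y_a$ $(1\le a\le2k)$.
\[
\begin{array}{l}
[X_i,X_j]=\sum_lc_{ijl}Z_l,\qquad[Y_a,X_i]=\sum_lq^a_{il}Z_l,\\[4pt]
\omega=\sum_iZ_i^*\wedge X_i^*+\sum_{a\le k}Y_{2a-1}^*\wedge Y_{2a}^* .
\end{array}
\]
These are the laws of $\mathcal S_{m,k}$. The value $k=1$ gives the largest component of $\mathcal S_m$. The value $k=0$ gives the largest number of parameters, because its orbits are smaller.

\medskip\noindent\textbf{Contact, dimension $2m+1$}

\smallskip\noindent The basis is $X_0,Y,T$ and $X_i,Z_i$ $(1\le i\le m-1)$.
\[
\begin{array}{l}
[X_0,X_i]=X_i,\quad[X_0,Y]=Y,\quad[X_0,Z_i]=2Z_i,\quad[X_0,T]=3T,\\[4pt]
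[X_i,X_j]=\sum_lc_{ijl}Z_l,\qquad[Y,X_i]=\sum_lq^1_{il}Z_l,\qquad[X_i,Z_i]=T .
\end{array}
\]
By the grading found in Subsection 3.2, the Lie algebra of a general point of the largest component of $\mathcal C_m$ has this form. On each of these algebras $T^*+Y^*$ is a contact form.

\begin{remark}
The formulas for the dimensions and for the numbers of parameters also hold for real Lie algebras, hence for simply connected real Lie groups. Indeed the real dimension of the set of real points of a variety is at most its complex dimension, and the families which attain our bounds can be built over $\mathbb R$ with the same count of parameters.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABD} A. Abouqateb, S. Benayadi, O. Dani, \emph{A complete description of solvable symplectic Lie algebras}, arXiv:2606.03449.

\bibitem{BC} O. Baues, V. Cort\'es, \emph{Symplectic Lie groups}, Ast\'erisque 379 (2016).

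\bibitem{BNV} S. R. Blackburn, P. M. Neumann, G. Venkataraman, \emph{Enumeration of finite groups}, Cambridge University Press, 2007.

\bibitem{Di} A. Diatta, \emph{Left invariant contact structures on Lie groups}, Differential Geom. Appl. 26 (2008), 544--552.

\bibitem{Fl} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. 37 (1962), 10--16.

\bibitem{GK} M. Goze, Yu. Khakimdjanov, \emph{Nilpotent Lie algebras}, Kluwer, 1996.

\bibitem{Hi} G. Higman, \emph{Enumerating $p$-groups I}, Proc. London Math. Soc. 10 (1960), 24--30.

\bibitem{KGM} Yu. Khakimdjanov, M. Goze, A. Medina, \emph{Symplectic or contact structures on Lie groups}, Differential Geom. Appl. 21 (2004), 41--54.

\bibitem{KN} A. A. Kirillov, Yu. A. Neretin, \emph{The variety $A_n$ of $n$-dimensional Lie algebra structures}, Amer. Math. Soc. Transl. (2) 137 (1987), 21--30.

\bibitem{MR} A. Medina, Ph. Revoy, \emph{Groupes de Lie \`a structure symplectique invariante}, in: Symplectic geometry, groupoids, and integrable systems, MSRI Publ. 20, Springer, 1991, 247--266.

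\bibitem{Mi} D. V. Millionschikov, \emph{Graded filiform Lie algebras and symplectic nilmanifolds}, Amer. Math. Soc. Transl. (2) 212 (2004), 259--279.

\bibitem{Ne} Yu. A. Neretin, \emph{An estimate for the number of parameters defining an $n$-dimensional algebra}, Math. USSR Izv. 30 (1988), 283--294.

\bibitem{Po} B. Poonen, \emph{The moduli space of commutative algebras of finite rank}, J. Eur. Math. Soc. 10 (2008), 817--836.

\bibitem{Si} C. C. Sims, \emph{Enumerating $p$-groups}, Proc. London Math. Soc. 15 (1965), 151--166.

\bibitem{Ve} M. Vergne, \emph{Cohomologie des alg\`ebres de Lie nilpotentes. Application \`a l'\'etude de la vari\'et\'e des alg\`ebres de Lie nilpotentes}, Bull. Soc. Math. France 98 (1970), 81--116.

\end{thebibliography}

\end{document}
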